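\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{corintro}{Corollary}
\newcommand{\eps}{\epsilon}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Hb}{\overline{\mathbf{H}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\sch}{/\!\!/}
\newcommand{\wG}{\widetilde{G}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Stab}{Stab}

\title{Kac-Moody lattices with more than two places}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Kac-Moody group $\Lambda$ over a large enough finite field $k$ is a lattice in the product $G_-\times G_+$ of its two completions. In this respect it resembles an arithmetic group over $k[t,t^{-1}]$. We show that further places of $k(t)$ can be added whenever the diagram is connected, $2$-spherical and properly contains an untwisted affine diagram, hence for every indefinite simply laced type. For each finite set $S$ of new places we obtain a finitely generated simple group $\Lambda_S$ which contains $\Lambda$ and is an irreducible lattice in a product $G_-\times G_S$. Unlike in the arithmetic case, the group $G_S$ is topologically simple. The groups $G_S$ fall into infinitely many local isomorphism classes. For simply laced diagrams we prove that isomorphisms between the new lattices come from isomorphisms of buildings, and that infinitely many isomorphism classes occur.
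\end{abstract}

\section{Introduction}

Let $k$ be a finite field. A Chevalley group over $k[t,t^{-1}]$ is an $S$-arithmetic group and also, up to a finite centre, an affine Kac-Moody group. Much of the theory of Kac-Moody groups over $k$ extends this coincidence to indefinite type. R\'emy \cite{Re99} and Carbone and Garland \cite{CG03} found that, for $k$ large, a Kac-Moody group $\Lambda$ is a lattice in the product $G_-\times G_+$ of its completions, and that the subgroup $U_+$ generated by the positive root groups is a lattice in $G_-$. The lattice $U_+$ is commensurated by $\Lambda$ \cite{RR06}. The analogue of strong rigidity for $\Lambda$ is the isomorphism theorem of Caprace and M\"uhlherr \cite{CM06}, extended to infinite fields in \cite{Ca09}. Caprace and R\'emy \cite{CR09} proved that, outside affine type, $\Lambda$ is simple modulo its centre.

An arithmetic group over $k[t,t^{-1}]$ is the first of infinitely many: one may invert any set of irreducible polynomials, and each of them contributes a new factor to the ambient group. In indefinite type only the two places $0$ and $\infty$ have been available, and there is a serious obstruction to finding more. Caprace and Monod \cite{CMo12} consider a lattice with faithful projections in a product of at least three cocompact isometry groups of proper CAT(0) spaces. They prove that if one factor is an irreducible simply laced complete Kac-Moody group, then the lattice is arithmetic.

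In this paper we show that all the other places can nevertheless be added. They do not produce new factors. Instead they merge with the place $0$ into a single simple locally compact group.

Throughout, $\Lambda$ denotes the quotient by its centre of a simply connected Kac-Moody group over $k$ in the sense of \cite{Ti87}, and $G_\pm$ is its closure in the automorphism group of the building $X_\pm$. If $\HH$ is a simply connected Chevalley group and $B$ is a ring, we write $\Hb(B)$ for the image of $\HH(B)$ in the adjoint group. For a monic irreducible polynomial $v$, let $F_v$ be the completion of $F=k(t)$ at $v$. The letter $S$ always denotes a set of monic irreducible polynomials different from $t$, and
\[
\OO_S=k[t,t^{-1}][v^{-1} : v\in S].
\]

\begin{thA}
Let $A$ be an indecomposable $2$-spherical generalized Cartan matrix which has a proper principal submatrix of untwisted affine type, and let $\HH$ be the simply connected Chevalley group belonging to that submatrix. Assume that $|k|$ is at least the size of $A$. For every $S$ there are a subgroup $\Lambda_S\leq G_-$ and a totally disconnected locally compact group $G_S$, with $\Lambda_\emptyset=\Lambda$ and $G_\emptyset=G_+$, such that the following hold.
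\begin{enumerate}
\item[(i)] The group $\Lambda_S$ is simple and commensurates $U_+$. It contains $\Lambda$ and a finite central extension of $\Hb(\OO_S)$.
\item[(ii)] The group $G_S$ is non-discrete and topologically simple, and $\Lambda_S$ is a lattice in $G_-\times G_S$ with dense projections.
\item[(iii)] If $S$ is finite, then $\Lambda_S$ is finitely generated and $G_S$ is compactly generated. Moreover, $G_S$ has an open subgroup whose quotient by a compact normal subgroup is $\prod_{v\in S\cup\{t\}}\Hb(F_v)$.
\item[(iv)] If $S\neq\emptyset$, then $G_S$ has no open pro-$\ell$ subgroup for any prime $\ell$. The groups $G_S$ with $S$ finite fall into infinitely many local isomorphism classes.
\end{enumerate}
\end{thA}

A minimal non-spherical simply laced diagram is affine. Hence the theorem applies to all indecomposable simply laced matrices of indefinite type, for instance to $E_n$ with $n\geq 10$. By (iv), the groups $G_S$ with $S\neq\emptyset$ are not locally isomorphic to complete Kac-Moody groups or to algebraic groups. For $|S|$ large, $\Lambda_S$ is not a Kac-Moody group over a finite field (Proposition~\ref{notKM}). Simple lattices in products are known from \cite{BM00}, \cite{CR09} and later work such as \cite{AL26}. We know of no earlier irreducible lattice with a factor $G_-$ as above which is not commensurable with a Kac-Moody group.

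The theorem has the following consequence for the isomorphism problem.

\begin{corintro}
Under the hypotheses of Theorem A, the commensurator of $U_+$ in $G_-$ is not finitely generated, and $\Lambda$ has infinite index in it. There are isomorphisms between finite index subgroups of $U_+$ which do not extend to automorphisms of the Kac-Moody group.
\end{corintro}

In rank two, large commensurators were found by Abramenko and R\'emy \cite{AR09} in the full automorphism group of the tree. Here the diagram is $2$-spherical and the new elements lie in $G_-$ itself.

Although the theorem of \cite{CM06} does not pass to finite index subgroups of $U_+$, it has a counterpart for the new lattices.

\begin{thB}
Let $\Lambda_S$ and $\Lambda'_{S'}$ be obtained from Theorem A for simply laced matrices $A,A'$ and fields $k,k'$ with at least $5$ elements. If $S\neq\emptyset$, then every isomorphism $\Lambda_S\to\Lambda'_{S'}$ is induced by an isomorphism of buildings $X_-\to X'_-$. In particular the fields and the diagrams are isomorphic. For fixed $A$, $k$ and affine submatrix, the groups $\Lambda_S$ with $S$ finite fall into infinitely many isomorphism classes.
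\end{thB}

The construction starts from a positive parabolic subgroup of affine type. Its unipotent radical is discrete in the \emph{negative} completion, so it is normalized by the closure there of the Levi factor. That closure is essentially $\HH(k((t^{-1})))$, and its rational points commensurate $U_+$. The simplicity of $G_S$ comes from the fact that adding a single place to $U_+$ already destroys residual finiteness.

Several ideas are taken from earlier work. Affine residues are used to bring arithmetic groups into Kac-Moody theory in \cite{CMo12}. The passage from non-residual finiteness to simplicity goes back to \cite{BM00}. For normal subgroups of commensurators, Schlichting completions and their local primes, see \cite{LMZ94}, \cite{SW13} and \cite{LR26}. The recovery of a building from finite subgroups and a torus follows the strategy of \cite{CM06}.

We do not determine the full commensurator of $U_+$, and we do not know whether $\Lambda_S$ is finitely presented when $S$ is finite and non-empty. Our method gives nothing for diagrams without an affine subdiagram.

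Section~2 fixes notation and collects some tools. In Section~3 we study the completed Levi factor and add one place. Section~4 contains the two simplicity theorems. Theorem A and its corollary are deduced in Section~5, and Theorem B is proved in Section~6.

\section{Preliminaries}

Our references for buildings and Kac-Moody groups are \cite{AB08}, \cite{Ma18} and \cite{Re02}. The following convention is in force from now on.

\emph{The matrix $A=(a_{ij})_{i,j\in I}$ is indecomposable, $a_{ij}a_{ji}\leq 3$ for $i\neq j$, and $J$ is a proper subset of $I$ of untwisted affine type. The field $k$ has characteristic $p$ and order $q\geq |I|$.}

It follows that $|J|\geq 3$ and $q\geq 4$, and that the Weyl group $W$ is irreducible, infinite and not affine.

\subsection{Kac-Moody groups and their completions}

Let $\Phi$ be the set of real roots, with simple roots $\alpha_i$ and simple reflections $s_i$. Let $U_\alpha$, $T$, $N$ and $B_\pm=T\ltimes U_\pm$ be the usual subgroups of $\Lambda$. The order of $T$ is prime to $p$. We regard $X_\pm$ as a set of chambers, with fundamental chamber $c_\pm$ and fundamental apartment $\Sigma_\pm$. Each panel has $q+1$ chambers. By $\Aut(X_\pm)$ we mean the group of type preserving automorphisms. We use the following known facts.

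\begin{enumerate}
\item[(K1)] The group $\Lambda$ is infinite, finitely generated and simple \cite{CR09}. The hypothesis of that paper, that the growth series of $W$ converges at $1/q$, follows from $q\geq|I|$.
\item[(K2)] The closure $\overline{U}_\eps$ of $U_\eps$ in $G_\eps$ is pro-$p$, and $\Stab_{G_\eps}(c_\eps)=T\ltimes\overline{U}_\eps$. The stabilizer of a spherical residue $R$ meeting $\Sigma_\eps$ is the semidirect product of a finite Levi factor $M_R\geq T$ and a normal pro-$p$ subgroup acting trivially on $R$ \cite{RR06,Re04}.
\item[(K3)] The group $U_+$ is sharply transitive on the chambers opposite $c_+$. Its stabilizer of a chamber at codistance $w$ from $c_+$ has order $q^{\ell(w)}$. It is a lattice in $G_-$ \cite{Re99,CG03}.
\item[(K4)] The group $U_\eps$ is generated by the $U_{\eps\alpha_i}$ with $i\in I$. This holds for every $2$-spherical matrix when $q\geq4$ \cite{AM97}.
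\end{enumerate}

We also use Tits' transitivity lemma \cite[Lemma 6.61]{AB08}, in the following form: a non-trivial subgroup $C\leq\Aut(X_\eps)$ normalized by $\Lambda$ is transitive on chambers. Indeed, $C$ is normal in the strongly transitive group $C\Lambda$.

Finally, every transitive subgroup of $\Aut(X_\eps)$ has a finitely generated transitive subgroup. It suffices to choose elements taking $c_\eps$ to each of its neighbours.

\begin{lem}\label{basic}
\begin{enumerate}
\item[(i)] The groups $G_\pm$ are topologically simple.
\item[(ii)] An element of $\Aut(X_-)$ fixing all chambers opposite $c_+$ is trivial.
\item[(iii)] No subgroup commensurable with $U_+$ is normalized by a transitive subgroup of $\Aut(X_-)$.
\item[(iv)] Every finite index subgroup of $U_+$ has trivial centralizer in $\Aut(X_-)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) (See also \cite{Re04}.) A non-trivial closed normal subgroup is transitive, so the quotient is profinite. The dense subgroup $\Lambda$ has trivial image in it by (K1).

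(ii) Let $x$ be at codistance $w\neq1$ from $c_+$, and choose $i$ with $\ell(ws_i)<\ell(w)$. All other chambers of the $i$-panel of $x$ are at codistance $ws_i$. By induction they are fixed, and hence so is $x$.

(iii) By (K3), the chamber stabilizers of such a subgroup are finite and of unbounded order.

(iv) The elements which centralize some finite index subgroup of $U_+$ form a group $C$, and $\Lambda$ normalizes $C$ because it commensurates $U_+$. If $C\neq1$, then $C$ has a finitely generated transitive subgroup. This subgroup centralizes a finite index subgroup of $U_+$, contrary to (iii).
\end{proof}

\subsection{Schlichting completions}

Let $\Gamma$ be a commensurated subgroup of a countable group $D$. The \textbf{Schlichting completion} $D\sch\Gamma$ is the closure of the image of $D$ in the symmetric group of $D/\Gamma$; see \cite[Section 3]{SW13}. The closure $K$ of the image of $\Gamma$ is the stabilizer of the trivial coset. It is compact and open, its preimage in $D$ is $\Gamma$, and it contains no non-trivial normal subgroup of $D\sch\Gamma$. A \textbf{section} of $K$ is a continuous quotient of a closed subgroup.

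\begin{lem}\label{sch}
\begin{enumerate}
\item[(i)] Let $D\to Y$ be a homomorphism with dense image, where $Y$ is a locally compact group without non-trivial compact normal subgroups. If $\Gamma$ is the preimage of a compact open subgroup, then $D\sch\Gamma\cong Y$.
\item[(ii)] Let $\Gamma\leq\Pi\leq D$. The closure of $\Pi$ in $D\sch\Gamma$ is open and maps onto $\Pi\sch\Gamma$, with kernel contained in $K$.
\item[(iii)] If $D$ is finitely generated, then $D\sch\Gamma$ is compactly generated and the finite simple sections of $K$ have bounded order.
\item[(iv)] If $D\leq G_-$ and $\Gamma$ is a lattice in $G_-$, then the diagonal copy of $D$ is a lattice in $G_-\times (D\sch\Gamma)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), the cosets of the given compact open subgroup are identified with $D/\Gamma$, and $Y$ acts faithfully and properly on them. For (ii), restrict the action to $\Pi/\Gamma$.

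In (iii), the set $D/\Gamma$ carries a connected invariant graph of some finite valency $n$. The group induced by $K$ on a ball about the trivial coset is an iterated extension of subgroups of direct powers of $\mathrm{Sym}(n)$. Its simple sections have order at most $n!$.

In (iv), the group $D$ meets the open subgroup $G_-\times K$ in the lattice $\Gamma$, and $D\,(G_-\times K)$ is the whole product.
\end{proof}

\section{The completion of an affine Levi factor}\label{levi}

\subsection{The setting}

Let $\Phi_J$ be the set of real roots supported on $J$. Let $L$ be generated by the $U_\alpha$ with $\alpha\in\Phi_J$, and $U_J^\pm$ by those with $\pm\alpha>0$. Since $q\geq4$, the group $L$ is perfect. Let $R$ be the $J$-residue of $c_-$. Let $V$ be the unipotent radical of the standard \emph{positive} parabolic subgroup of type $J$. By the Levi decomposition \cite[6.2.2]{Re02}, the group $L$ normalizes $V$, and
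\[
U_+=U_J^+\ltimes V,\qquad \Stab_{U_+}(R)=U_J^+.
\]

Put $F_\infty=k((t^{-1}))$, and let $x_\beta(\cdot)$ and $h_\beta(\cdot)$ be the standard elements of $\HH$. We recall the description of untwisted affine Kac-Moody groups as loop groups; see \cite[\S7.6]{Ma18}. The residue $R$ is the Bruhat-Tits building of $\HH(F_\infty)$, and $L$ induces $\Hb(k[t,t^{-1}])$ on it. The root group $U_{\beta+n\delta}$, where $\delta$ is the null root, acts as $x_\beta(kt^n)$. The image of $U_J^+$ has finite index in $\Hb(k[t])$ and contains $x_\beta(tk[t])$ for all $\beta$.

The following facts are in \cite{St68}. If $B$ is a field or a Euclidean ring, for instance a localization of $k[t]$, then $\HH(B)$ is generated by the subgroups $x_\beta(B)$. If $B$ is a field containing $k$, then $\Hb(B)$ is simple.

\subsection{The closure of the Levi factor}

Let $E$ and $Q$ be the closures of $L$ and $U_J^-$ in $G_-$, and let $\pi\colon E\to\Aut(R)$ be the restriction map.

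\begin{prop}\label{E}
\begin{enumerate}
\item[(i)] The group $E$ normalizes $V$, and $E\cap V=1$.
\item[(ii)] The group $Q$ is open in $E$ and centralizes $U_{\alpha_j}$ for all $j\notin J$.
\item[(iii)] We have $\pi(E)=\Hb(F_\infty)$ and $\ker\pi\leq T\cap L$.
\item[(iv)] The group $E$ has no proper closed normal subgroup of finite index. In particular $\ker\pi$ is central.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The group $V$ is discrete in $G_-$ by (K3). Its normalizer is therefore closed, and it contains $L$. Moreover $E$ stabilizes $R$, whereas $\Stab_V(R)=1$.

(ii) The stabilizer of $c_-$ in $L$ is $(T\cap L)U_J^-$. Hence its stabilizer in $E$ is $(T\cap L)\ltimes Q$, and $Q$ is open. The group $U_J^-$ is generated by the $U_{-\alpha_i}$ with $i\in J$, and these commute with $U_{\alpha_j}$ for $j\notin J$.

(iii) The map $\pi$ is proper because $\Stab_E(c_-)$ is compact. Thus $\pi(E)$ is the closure of $\pi(L)$, which is $\Hb(F_\infty)$.

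Let $Z=\ker\pi$, so that $Z\leq(T\cap L)\ltimes Q$. The group $Z\cap Q$ is the unique Sylow pro-$p$ subgroup of $Z$, and is therefore normal in $E$. By (ii) it centralizes the subgroup $V_0\leq V$ generated by the $L$-conjugates of the $U_{\alpha_j}$ with $j\notin J$. By (K4) we have $U_J^+V_0=U_+$, whence $V_0=V$. So $Z\cap Q$ fixes every chamber of $uR$, for every $u\in V$. These chambers include $VU_J^+c_-=U_+c_-$. Lemma~\ref{basic}(ii) gives $Z\cap Q=1$.

Now let $\tau u\in Z$, with $\tau\in T\cap L$ and $u\in Q$. The element $\pi(u)=\pi(\tau)^{-1}$ lies in a pro-$p$ group and has order prime to $p$. Hence $u\in Z\cap Q=1$.

(iv) A closed normal subgroup $E_1$ of finite index maps onto the infinite simple group $\Hb(F_\infty)$. Thus $E/E_1$ is a quotient of the abelian group $Z$. It is also a quotient of the perfect group $L$, so it is trivial. For the last assertion, apply this to the centralizer of $Z$.
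\end{proof}

\subsection{Adding one place}

For a subring $B$ of $F_\infty$ containing $k$, put $\Delta(B)=\pi^{-1}(\Hb(B))$. By Proposition~\ref{E}(iii) we have $\Delta(k[t,t^{-1}])=L$. Set
\[
\Gamma=\Delta(k[t])\ltimes V,\qquad
\Pi_v=\Delta(k[t,v^{-1}])\ltimes V,
\]
where $v$ is a monic irreducible polynomial. These are subgroups of $G_-$ by Proposition~\ref{E}(i). The group $\Gamma$ lies in $\Lambda$ and contains $U_+$ with finite index. It is therefore a finitely generated lattice in $G_-$.

By (K2), the intersection of $\Lambda$ with the compact open subgroup $\overline{U}_+$ of $G_+$ is $U_+$. Hence $\Gamma$ is also the intersection of $\Lambda$ with a compact open subgroup of $G_+$, and Lemma~\ref{sch}(i) gives
\begin{equation}\label{Gplus}
\Lambda\sch\Gamma\cong G_+.
\end{equation}

Let $\oo_v$ be the valuation ring of $F_v$ and $k_v$ its residue field.

\begin{prop}\label{Pi}
The group $\Pi_v$ is finitely generated and commensurates $\Gamma$, and $\Pi_v\sch\Gamma\cong\Hb(F_v)$. The group $\Pi_v$ is not residually finite.
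\end{prop}

\begin{proof}
Conjugation by $h_\beta(v)$ multiplies the argument of $x_\beta$ by $v^2$. So $\Pi_v$ is generated by $\Gamma$ and lifts of the finitely many elements $h_\beta(v)$.

Consider the homomorphism $\Pi_v\to\Hb(k[t,v^{-1}])\to\Hb(F_v)$. Its image is dense, since $k[t,v^{-1}]$ is dense in $F_v$. The preimage of $\Hb(\oo_v)$ is $\Gamma$, since $k[t,v^{-1}]\cap\oo_v=k[t]$. Thus $\Gamma$ is commensurated and Lemma~\ref{sch}(i) applies.

As $A$ is indecomposable, there are $i\in J$ and $j\notin J$ with $a_{ij}\neq0$. By the Chevalley commutator formula we may choose $x\in U_{\alpha_i}$ and $y\in U_{\alpha_j}$ with $xyx^{-1}y^{-1}\neq1$. Let $P$ be a normal subgroup of finite index in $\Pi_v$. The group $\Delta(k[t,v^{-1}])$ is dense in $E$, because it contains $\ker\pi$ and $k[t,v^{-1}]$ is dense in $F_\infty$. By Proposition~\ref{E}(iv), its intersection with $P$ is still dense in $E$. We can therefore write $x=du$ with $d\in P$ and $u\in Q$. Since $u$ commutes with $y$, we obtain
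\[
xyx^{-1}y^{-1}=dyd^{-1}y^{-1}\in P.
\]
This element is non-trivial and does not depend on $P$.
\end{proof}

\section{Simplicity}

\subsection{The lattice}

We define
\[
\Lambda_S=\langle\Lambda,\Delta(\OO_S)\rangle\leq G_-.
\]
By partial fractions, $\OO_S$ is the sum of $k[t,t^{-1}]$ and the rings $k[t,v^{-1}]$ with $v\in S$. Hence $\Lambda_S$ is generated by $\Lambda$ and the groups $\Pi_v$ with $v\in S$. In particular it commensurates $\Gamma$, and it is finitely generated if $S$ is finite.

\begin{theo}\label{simple1}
The group $\Lambda_S$ is simple.
\end{theo}

\begin{proof}
Let $P$ be a normal subgroup. By (K1), either $P\cap\Lambda=1$ or $\Lambda\leq P$.

Suppose that $P\cap\Lambda=1$, and let $g\in P$. For $\gamma\in\Gamma\cap g^{-1}\Gamma g$ we have $g\gamma g^{-1}\gamma^{-1}\in P\cap\Gamma=1$. So $g$ centralizes a finite index subgroup of $\Gamma$, and $g=1$ by Lemma~\ref{basic}(iv).

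Suppose that $\Lambda\leq P$. Choose $a\in k^\times$ with $a^2\neq1$. For $f\in\OO_S$, the element $x_\beta(f)$ is the commutator of $h_\beta(a)\in\pi(L)$ with $x_\beta(f/(a^2-1))$. Since $\ker\pi\leq L$, the normal closure of $L$ in $\Delta(\OO_S)$ is all of $\Delta(\OO_S)$. Hence $P=\Lambda_S$.
\end{proof}

\subsection{The second factor}

Put $\wG_S=\Lambda_S\sch\Gamma$. By Theorem~\ref{simple1} we may regard $\Lambda_S$ as a dense subgroup of $\wG_S$. Let $K$ be the closure of $\Gamma$ in $\wG_S$.

\begin{theo}\label{simple2}
Every proper closed normal subgroup of $\wG_S$ is finite and central.
\end{theo}

\begin{proof}
Let $P$ be such a subgroup. Since $\Lambda_S$ is simple and dense, $P\cap\Lambda_S=1$.

\medskip\noindent\emph{Step 1: $P\cap K=1$.}
Let $\Pi$ be $\Lambda$ or one of the groups $\Pi_v$ with $v\in S$, and let $O$ be its closure in $\wG_S$. By (K1), (\ref{Gplus}) and Proposition~\ref{Pi}, the group $\Pi$ is not residually finite and $\Pi\sch\Gamma$ is topologically simple. The map $O\to\Pi\sch\Gamma$ has compact kernel contained in $K$. The image of $P\cap O$ is therefore a closed normal subgroup, and it is trivial or everything.

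In the second case $O=(P\cap O)K$, so that $O/(P\cap O)$ is profinite. This is impossible, because $\Pi$ embeds in that group. Hence $P\cap O\leq K$. This means that $P\cap K=P\cap O$, and so $\Pi$ normalizes $P\cap K$.

The groups $\Pi$ generate a dense subgroup of $\wG_S$. Thus $P\cap K$ is a normal subgroup of $\wG_S$ contained in $K$, and it is trivial. In particular $P$ is discrete.

\medskip
Put $D=\Lambda_S\cap PK$. This group contains $\Gamma$ and is dense in $PK$.

\medskip\noindent\emph{Step 2: $D$ is discrete or dense in $G_-$.}
The argument is close to that of \cite[Proposition 2.5]{CMo11}. Let $K_-=\Stab_{G_-}(c_-)$, and let $Y$ be the closure of the diagonal image of $\Lambda_S$ in $G_-\times(\wG_S/P)$.

Suppose that $D$ is not discrete in $G_-$. Then $D\cap K_-$ is an infinite subgroup of the compact group $K_-\times(PK/P)$. So it contains a sequence of elements $d_n\neq1$ which tends to $1$ in both factors.

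Fix a finite symmetric generating set $\Theta$ of $\Gamma$. By Lemma~\ref{basic}(ii), the element $d_n$ moves some chamber of $\Gamma c_-$. Choose $\gamma_n\in\Gamma$ of minimal word length such that $e_n=\gamma_nd_n\gamma_n^{-1}$ is not in $K_-$. By minimality, $e_n$ lies in the compact set
\[
\Big(\bigcup_{\theta\in\Theta}\theta K_-\theta^{-1}\Big)\setminus K_-.
\]
After passing to a subsequence, $e_n$ converges in $G_-$ to an element $g\neq1$. In $\wG_S/P$ the $\gamma_n$ lie in the compact group $PK/P$, so there $e_n$ still tends to $1$. Hence $(g,1)\in Y$.

The closed subgroup $Y\cap(G_-\times1)$ of $G_-$ is thus non-trivial. It is normalized by the dense subgroup $\Lambda_S$, so it equals $G_-$ by Lemma~\ref{basic}(i). Since $D$ is dense in the open subgroup $Y\cap(G_-\times PK/P)$ of $Y$, it follows that $D$ is dense in $G_-$.

\medskip\noindent\emph{Step 3: $D$ is not dense in $G_-$.}
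Otherwise there are $g_1,\dots,g_m\in D$ which generate a group transitive on $X_-$. Write $g_i=z_iu_i$ with $z_i\in P$ and $u_i\in K$. As $P$ is discrete and normal, each $z_i$ has open centralizer. Choose an open normal subgroup $K_1$ of $K$ centralized by all the $z_i$. Every $g_i$ normalizes $K_1$, and hence normalizes $\Lambda_S\cap K_1$. The latter has finite index in $\Gamma$, which contradicts Lemma~\ref{basic}(iii).

\medskip
Thus $D$ is discrete in $G_-$. It contains the lattice $\Gamma$, so
\[
|P|=[PK:K]=[D:\Gamma]<\infty.
\]
The infinite simple group $\Lambda_S$ acts trivially by conjugation on the finite group $P$. By density, $P$ is central.
\end{proof}

In particular the centre of $\wG_S$ is finite, and
\[
G_S=\wG_S/Z(\wG_S)
\]
is topologically simple. It is non-discrete since $K$ is infinite.

\section{Local structure and the proof of Theorem A}

\subsection{Local primes}

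A prime $\ell$ is a \textbf{local prime} of a totally disconnected locally compact group if its compact open subgroups have infinite Sylow pro-$\ell$ subgroups. Locally isomorphic groups have the same local primes.

For $v\neq t$, let $\Omega_v$ be the non-abelian finite simple group $\Hb(k_v)$. Since $tk[t]$ maps onto $k_v$, the reduction map $\Gamma\to\Hb(k[t])\to\Omega_v$ sends $U_J^+$ onto $\Omega_v$.

\begin{prop}\label{primes}
If $v\in S$, then every prime divisor of $|\Omega_v|$ is a local prime of $G_S$.
\end{prop}

\begin{proof}
It suffices to treat $\wG_S$. By Proposition~\ref{Pi} and Lemma~\ref{sch}(ii), the reduction map extends to a continuous surjection $r\colon K\to\Omega_v$. Let $C\leq K$ be the kernel of the map from the closure of $\Lambda$ onto $G_+$.

The group $r(C)$ is normal in $\Omega_v$. If it were trivial, then $r$ would factor through $K/C\leq G_+$, and $\Omega_v$ would be a continuous quotient of the pro-$p$ group $\overline{U}_+$. Hence $r(C)=\Omega_v$.

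Let $\ell$ divide $|\Omega_v|$ and suppose that $\ell$ is not a local prime. Then $C$ has an open normal subgroup of order prime to $\ell$. Let $C_1$ be the largest one. It is normalized by $\Lambda$, and $r(C_1)=1$ because $\Omega_v$ is simple. By (K1), the group $\Lambda$ acts trivially on the finite group $C/C_1$. So $r(\Gamma)=\Omega_v$ centralizes $r(C)=\Omega_v$, which is absurd.
\end{proof}

\subsection{The main theorem and its corollary}

\begin{proof}[Proof of Theorem A]
We have $\Lambda_\emptyset=\Lambda$, and $G_\emptyset=G_+$ by (\ref{Gplus}). Assertion (i) follows from Proposition~\ref{E} and Theorem~\ref{simple1}.

By Lemma~\ref{sch}(iv), the group $\Lambda_S$ is a lattice in $G_-\times\wG_S$. It remains a lattice after division by the finite group $Z(\wG_S)$. Both projections are dense. With Theorem~\ref{simple2}, this proves (ii).

Let $S$ be finite. Then $\Lambda_S$ is finitely generated, and so $G_S$ is compactly generated. Put $\Pi=\Delta(\OO_S)\ltimes V$. The ring $\OO_S$ is dense in $\prod_{v\in S\cup\{t\}}F_v$, so $\Pi$ has dense image in $\prod_{v\in S\cup\{t\}}\Hb(F_v)$. The preimage of $\prod\Hb(\oo_v)$ is $\Gamma$. By Lemma~\ref{sch}(i) and (ii), the closure $O$ of $\Pi$ in $\wG_S$ is open and maps onto this product with compact kernel. The kernel contains $O\cap Z(\wG_S)$, since the product has trivial centre. This proves (iii).

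The order of $\Omega_v$ has at least two prime divisors, so the first assertion of (iv) follows from Proposition~\ref{primes}. If $S$ is finite, then $G_S$ has only finitely many local primes by Lemma~\ref{sch}(iii). On the other hand, every prime $\ell\neq p$ divides some $|\Omega_v|$: take $v$ of degree $d$, where $q^d-1$ is divisible by a large power of $\ell$. Thus infinitely many sets of local primes occur.
\end{proof}

\begin{proof}[Proof of the Corollary]
Let $\mathcal{C}$ be the commensurator of $U_+$ in $G_-$. It contains every $\Pi_v$. Hence the closure of $\Gamma$ in $\mathcal{C}\sch\Gamma$ maps onto every $\Omega_v$. By Lemma~\ref{sch}(iii), the group $\mathcal{C}$ is not finitely generated. So the finitely generated subgroup $\Lambda$ has infinite index.

Identify $U_+$ with the corresponding subgroup of the simply connected Kac-Moody group $\mathcal{G}$. By \cite[Corollary 2]{CM06}, every automorphism of $\mathcal{G}$ is a product of inner, diagonal, graph, field and sign automorphisms. Thus $\mathrm{Out}(\mathcal{G})$ is finite.

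Each $g\in\mathcal{C}$ defines an isomorphism $U_+\cap g^{-1}U_+g\to gU_+g^{-1}\cap U_+$. Suppose that the isomorphisms defined by $g$ and $h$ extend to automorphisms of $\mathcal{G}$ in the same outer class. Then, for some $\lambda\in\Lambda$, the element $h^{-1}\lambda g$ centralizes a finite index subgroup of $U_+$. Lemma~\ref{basic}(iv) gives $h\in\Lambda g$. So the elements whose isomorphisms extend lie in finitely many cosets of $\Lambda$.
\end{proof}

Every finite subgroup of $G_-$ stabilizes a spherical residue \cite[Proposition 2.2]{CM06}. By (K2), the part of its order prime to $p$ is therefore at most a constant $\kappa$ which depends only on $A$ and $k$.

\begin{prop}\label{notKM}
If $|S|\geq2\log_2\kappa$, then $\Lambda_S$ is not isomorphic to the quotient by its centre of a split Kac-Moody group over a finite field.
\end{prop}

\begin{proof}
Suppose that it is. Let $d$ be the largest rank of a spherical residue of the corresponding twin building, and let $M$ be a finite Levi factor of rank $d$. If the defining characteristic is not $p$, then $M$ has a subgroup of order at least $2^d$ and prime to $p$. If it is $p$, then the index of a Borel subgroup of $M$ is at least $2^d$ and prime to $p$. So $2^d\leq\kappa$.

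The Kac-Moody group acts properly, by semisimple isometries, on the product of the CAT(0) realizations of its two buildings. This product has dimension $2d$. By the flat torus theorem \cite[II.7.1]{BH99}, free abelian subgroups have rank at most $2d$. But $\pi^{-1}(h_\beta(\OO_S^\times))$ contains a free abelian group of every finite rank up to $|S|+1$.
\end{proof}

\section{Isomorphisms in the simply laced case}

In this section $A$ and $A'$ are simply laced and $q,q'\geq5$. Objects attached to $(A',k')$ carry a prime. We write $\Sigma'=\Sigma'_-$, and $(\cdot\,|\,\cdot)$ for the bilinear form on a root lattice given by the Cartan matrix. Isomorphisms of buildings are allowed to relabel types.

\subsection{Embeddings into a completion}

The chambers of $X'_-$ fixed by $T'$ are exactly those of $\Sigma'$ \cite[Lemma 2.11]{CM06}. Consequently the normalizer of $T'$ stabilizes $\Sigma'$. Also, every $T'$-invariant residue meets $\Sigma'$, as one sees by projecting $c'_-$ onto it. For $\beta\in\Phi'$, the chambers of $\Sigma'$ fixed by $U'_\beta$ form the half-apartment
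\[
\mathcal{H}(\beta)=\{wc'_- : w^{-1}\beta<0\}.
\]

We recall some properties of the finite Levi factors $M_R$, which are groups of Lie type. They have no non-trivial normal $p$-subgroup. Their Sylow $p$-subgroups correspond to the chambers of $R$, and the normalizers of these subgroups are the chamber stabilizers. The $T$-invariant Sylow $p$-subgroups correspond to the chambers in the fundamental apartment. The root groups in $M_R$ are the minimal non-trivial intersections of $T$-invariant Sylow $p$-subgroups. Two of them are opposite if and only if they do not generate a $p$-group.

\begin{prop}\label{embed}
Let $\varphi\colon\Lambda\to G'_-$ and $\psi\colon\Lambda'\to G_-$ be injective homomorphisms. Then there are a sign $\eps$ and a $\varphi$-equivariant isomorphism $X_\eps\to X'_-$.
\end{prop}

\begin{proof}
We may conjugate $\varphi$ and $\psi$ freely. Steps 1 to 3 apply to both maps.

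\medskip\noindent\emph{Step 1: the torus.}
By (K3), the group $\Lambda$ has finite $p$-subgroups of unbounded order. Hence $p=p'$.

Let $M\geq T$ be a finite Levi factor of $\Lambda$ of largest order. The group $\varphi(M)$ stabilizes a spherical residue $R'$. As $M$ has no non-trivial normal $p$-subgroup, it embeds in a Levi factor of $R'$ by (K2). The same argument for $\psi$ shows that the largest orders of finite Levi factors in $\Lambda$ and $\Lambda'$ agree. So the embedding is an isomorphism.

This isomorphism preserves normalizers of Sylow $p$-subgroups. Hence $|T|=|T'|$, and $\varphi(T)$ fixes a chamber. By (K2) and the profinite Schur-Zassenhaus theorem, we may assume that $\varphi(T)=T'$. Then $\varphi(N)$ stabilizes $\Sigma'$, and we obtain a homomorphism $\bar\varphi\colon W\to W'$.

\medskip\noindent\emph{Step 2: the roots.}
The residue $R'$ now meets $\Sigma'$, and the isomorphism $M\to M'_{R'}$ takes $T$ to $T'$. It therefore takes pairs of opposite root groups to pairs of opposite root groups. Thus $q=q'$, and the following holds for the roots $\alpha$ of $M$.

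\begin{quote}
There is a panel $\rho$ meeting $\Sigma'$ and stabilized by $\varphi(U_\alpha)$ and $\varphi(U_{-\alpha})$. Each of these two groups fixes exactly one chamber of $\rho$, and these are the two chambers of $\rho\cap\Sigma'$.
\end{quote}

Since $W$ is transitive on $\Phi$, this holds for all $\alpha\in\Phi$. The reflection $s_\alpha$ has a representative in $\langle U_\alpha,U_{-\alpha}\rangle$ which exchanges the two root groups. So $\bar\varphi(s_\alpha)$ is the reflection stabilizing $\rho$.

Define $b(\alpha)\in\Phi'$ by requiring that $\mathcal{H}(b(\alpha))$ contain the chamber of $\rho\cap\Sigma'$ fixed by $\varphi(U_\alpha)$, but not the other one. Projection onto $\rho$ shows that every chamber of $\Sigma'$ fixed by $\varphi(U_\alpha)$ lies in $\mathcal{H}(b(\alpha))$. Hence $b(\alpha)$ does not depend on $\rho$, and
\[
\bar\varphi(s_\alpha)=s_{b(\alpha)},\qquad b(w\alpha)=\bar\varphi(w)b(\alpha).
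\]
We shall need the following observation.

\begin{quote}
$(*)$ Let $\Psi\subset\Phi$ be such that the $U_\alpha$ with $\alpha\in\Psi$ generate a finite $p$-group $P$. Let $R_1$ be a spherical residue stabilized by $\varphi(TP)$. Then $\varphi(P)$ fixes a chamber of $R_1\cap\Sigma'$, and this chamber lies in $\mathcal{H}(b(\alpha))$ for all $\alpha\in\Psi$.
\end{quote}

Indeed, by the theorem of Borel and Tits \cite{BT71}, some parabolic subgroup of $M'_{R_1}$ contains the normalizer of the image of $P$, and has that image in its unipotent radical. The corresponding residue is fixed chamberwise by $\varphi(P)$. It is $T'$-invariant, so it meets $\Sigma'$.

\medskip\noindent\emph{Step 3: $\bar\varphi$ is injective.}
Put $\beta_i=b(\alpha_i)$, and let $i\neq j$. The reflections $s_i$ and $s_j$ act differently on $T$, because the character
\[
s_j\alpha_i-s_i\alpha_i=2\alpha_i-a_{ij}\alpha_j
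\]
is non-trivial on $T$. Indeed, if $a_{ij}=-1$ it takes the value $a^3$ on $\alpha_i^\vee(a)$. If $a_{ij}=0$ it takes the value $a^{-2}$ on $\alpha_l^\vee(a)$, where $l$ is a neighbour of $i$. Since $q\geq5$, neither value is always $1$.

Hence $s_{\beta_i}\neq s_{\beta_j}$, and their product has the same order, $2$ or $3$, as $s_is_j$. This gives $(\beta_i|\beta_j)=\pm a_{ij}$.

Suppose that $a_{ij}=-1$ and $(\beta_i|\beta_j)=1$. The set $\Psi=\{\alpha_i,-\alpha_j,\alpha_i+\alpha_j\}$ is a positive system of type $A_2$, and $b(\Psi)=\{\beta_i,-\beta_j,\beta_j-\beta_i\}$. These three roots have sum zero, so their half-apartments have no common chamber. This contradicts $(*)$. Therefore $(\beta_i|\beta_j)=a_{ij}$ for all $i,j$.

The linear map $\alpha_i\mapsto\beta_i$ between the root lattices thus preserves the forms and is $\bar\varphi$-equivariant. Suppose that $\bar\varphi(w)=1$ with $w\neq1$, and choose $i$ with $w\alpha_i<0$. Then $\alpha_i-w\alpha_i$ is a non-zero vector with non-negative coordinates in the kernel of this map, and hence in the kernel of $A$. This is impossible in indefinite type \cite[Theorem 4.3]{Kac90}.

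\medskip\noindent\emph{Step 4: the building.}
A $2$-spherical Coxeter group without affine components is co-Hopfian \cite[Corollary B]{Ca06}. So the injective endomorphism $\bar\psi\bar\varphi$ of $W$ is bijective, and $\bar\varphi$ is an isomorphism. All Coxeter generating sets of an infinite irreducible $2$-spherical Coxeter group of finite rank are conjugate \cite{CM07,FHM06}. After conjugating by an element of $N'$, we may therefore assume that $\bar\varphi(s_i)=s'_{\sigma(i)}$ for a diagram isomorphism $\sigma$.

Now $\beta_i=\pm\alpha'_{\sigma(i)}$. The sign does not depend on $i$, since $(\beta_i|\beta_j)=a_{ij}$ and the diagram is connected. Choose $\eps$ so that $b(\eps\alpha_i)=-\alpha'_{\sigma(i)}$ for all $i$.

Let $I_0\subset I$ be a maximal spherical subset. The image under $\varphi$ of the standard Levi factor of type $I_0$ stabilizes a spherical residue $R_1$. This residue meets $\Sigma'$, and $R_1\cap\Sigma'$ is invariant under $W'_{\sigma(I_0)}$. Since $\sigma(I_0)$ is maximal spherical, $R_1$ is the $\sigma(I_0)$-residue of $c'_-$; compare \cite[Corollary 2.8]{CM06}. The only chamber of $R_1\cap\Sigma'$ lying in $\mathcal{H}(-\alpha'_{\sigma(i)})$ for all $i\in I_0$ is $c'_-$. By $(*)$, the group $\varphi(U_{\eps\alpha_i})$ fixes $c'_-$ for every $i\in I_0$.

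Letting $I_0$ vary and using (K4), we see that $\varphi(B_\eps)$ fixes $c'_-$. So $gc_\eps\mapsto\varphi(g)c'_-$ is a well defined equivariant map $X_\eps\to X'_-$. By the Bruhat decomposition, it sends chambers at distance $w$ to chambers at distance $\bar\varphi(w)$. It is therefore injective. As $q=q'$, it maps panels onto panels, so it is also surjective.
\end{proof}

\subsection{The groups induced on affine residues}

\begin{prop}\label{rank}
Let $S$ be finite. The groups induced on the residues of irreducible affine type of $X_-$ by their stabilizers in $\Lambda_S$ have free abelian subgroups of bounded rank only.
\end{prop}

\begin{proof}
By transitivity it suffices to consider the finitely many such residues containing $c_-$. Their types are untwisted. We fix one of them, and use for it the notation $R$, $U_J^+$, $\HH$, $\Omega_v$ introduced above. It need not be the residue used to define $\Lambda_S$.

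The stabilizer of $R$ in $G_-$ induces on $R$ a group containing $\Hb(F_\infty)$ with finite index. Let $\Xi$ be the intersection of $\Hb(F_\infty)$ with the group induced by $\Stab_{\Lambda_S}(R)$. It is enough to treat $\Xi$.

The group $U_J^+=\Stab_{U_+}(R)$ is commensurated by $\Stab_{\Lambda_S}(R)$. Hence $\Xi$ commensurates $\Hb(k[t])$. Conjugation by an element of $\Xi$ thus takes a Zariski dense set of $F$-points to $F$-points, and is defined over $F$. It follows that $\Xi\leq\HH^{\mathrm{ad}}(F)$.

Let $v\neq t$, and let $o_v$ be the vertex fixed by $\HH(\oo_v)$ in the Bruhat-Tits building of $\HH(F_v)$. Suppose that some $\xi\in\Xi$, induced by $g\in\Lambda_S$, moves $o_v$. The group
\[
U_J^+\cap gU_+g^{-1}=U_J^+\cap gU_J^+g^{-1}
\]
fixes both $o_v$ and $\xi o_v$, and hence fixes a point of the link of $o_v$. So its image in $\Omega_v$ is a proper subgroup.

Recall that $U_J^+$ maps onto the simple group $\Omega_v$. The kernel of its action on the orbit of $gU_+\in\Lambda_S/U_+$ must therefore have trivial image in $\Omega_v$. Thus $\Omega_v$ is a section of the closure of $U_+$ in $\Lambda_S\sch U_+$. By Lemma~\ref{sch}(iii), this happens for only finitely many $v$.

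Consequently $\Xi\leq\HH^{\mathrm{ad}}(\OO_{S^*})$ for some finite set $S^*$. That group acts properly on a finite product of Euclidean buildings, and the flat torus theorem gives the required bound.
\end{proof}

\subsection{The isomorphism theorem}

\begin{proof}[Proof of Theorem B]
Let $\varphi\colon\Lambda_S\to\Lambda'_{S'}$ be an isomorphism, with $S\neq\emptyset$. Apply Proposition~\ref{embed} to the restrictions of $\varphi$ and $\varphi^{-1}$. We obtain a $\Lambda$-equivariant isomorphism $f\colon X_\eps\to X'_-$.

Suppose that $\eps=+$. Then $\Lambda_S$ acts transitively on $X'_-$ through $\varphi$, and the stabilizer of $f(c_+)$ contains $U_+$. By (\ref{Gplus}), the group $U_+$ contains an intersection of finitely many conjugates of $\Gamma$. So $\varphi$ extends to a continuous homomorphism $\wG_S\to G'_-$. Its kernel is finite by Theorem~\ref{simple2}. Hence $\wG_S$ has an open pro-$p$ subgroup, contrary to Theorem A(iv). Thus $\eps=-$.

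The map $g\mapsto g^*=f^{-1}\varphi(g)f$ is a homomorphism $\Lambda_S\to\Aut(X_-)$ which is the identity on $\Lambda$. For $\gamma\in\Gamma\cap g^{-1}\Gamma g$ we have
\[
g^*\gamma(g^*)^{-1}=(g\gamma g^{-1})^*=g\gamma g^{-1}.
\]
Lemma~\ref{basic}(iv) gives $g^*=g$. So $\varphi$ is induced by $f$.

Finally, fix $A$, $k$ and $J$. For $S$ finite and non-empty, let $n(S)$ be the largest rank occurring in Proposition~\ref{rank}. By what we have just proved, $n(S)$ depends only on the isomorphism class of $\Lambda_S$. The stabilizer of $R$ in $\Lambda_S$ induces on $R$ a group containing $\Hb(\OO_S)$, so $n(S)\geq|S|+1$. Therefore $n(S)$ takes infinitely many values.
\end{proof}

\end{document}
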